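\documentclass{amsart}

\usepackage{hyperref}
\usepackage{enumerate}
\usepackage{mathrsfs}
\usepackage{amssymb}

\theoremstyle{plain}
    \newtheorem{theorem}{Theorem}[section]
    \newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
    \newtheorem*{remark}{Remark}

\newcommand{\A}{\mathscr{A}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Set}{\mathbf{Set}}
\newcommand{\Vect}{\mathbf{Vect}}
\newcommand{\Cat}{\mathbf{Cat}_\infty}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Nat}{\mathrm{Nat}}
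\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\ox}{\otimes}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ra}{\longrightarrow}

\begin{document}

\title{Prescribed centres for monoidal categories and rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{monoidal centre, Day convolution, Cayley functor, Hochschild
cohomology, Deligne conjecture}

\begin{abstract}
Pastro and Street described the centre of the convolution category on a closed
monoidal category as convolution on a braided promonoidal category, obtained
by localizing their double. We take up the inverse problem of deciding which
structures occur as centres. Every small braided monoidal category is the
centre of a monoidal category. Every braided convolution category, of sets or
of vector spaces, is the centre of a convolution category. Every braided finite
tensor category, modular or not, is the centre of a finite abelian monoidal
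category with exact tensor product. We then prove a converse to Deligne's
conjecture: every $E_2$-ring spectrum is the Hochschild cohomology of an
associative ring spectrum. Over a ground field $k$, the corresponding statement
holds if and only if $k$ is algebraic over $\Q$. The positive results all come
from making the Cayley functor fully faithful.
\end{abstract}

\maketitle

\section{Introduction}

For a monoidal category $\T$, the \emph{centre} $\Z\T$ is a braided monoidal
category~\cite{JS}. For a ring spectrum or differential graded (dg) algebra
$A$, the centre is the \emph{Hochschild cohomology} $\HH(A)$. It is an
$E_2$-algebra; this is Deligne's conjecture, proved in~\cite{KS,MS,HA} among
other places. When $\A$ is a closed monoidal $\V$-category, Pastro and
Street~\cite{PS} identified the centre of the convolution category $[\A,\V]$
with convolution on a braided promonoidal category, a localization of the
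double of $\A$.

Here we start from the braided structure, or the $E_2$-structure, and look for
something of which it is the centre. There are four results:
\begin{enumerate}
\item every small braided monoidal category is a centre and, for $\V$ the
category of sets or of vector spaces, every braided convolution category
$[\A,\V]$ is the centre of a convolution category;

\item every braided finite tensor category is the centre of a finite abelian
monoidal category whose tensor product is exact;

\item every $E_2$-ring spectrum is equivalent, as an $E_2$-ring, to $\HH(A)$
for some associative ring spectrum $A$; and,

\item for a field $k$, every $E_2$-algebra over $k$ is the $k$-linear
Hochschild cohomology of a dg algebra if and only if $k$ is algebraic over
$\Q$.
\end{enumerate}
The first two are in Theorem~\ref{thm-braided}, the third is in
Theorem~\ref{thm-deligne}, and the fourth is Theorem~\ref{thm-fields}.

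The inverse problem has been studied most for modular categories. A modular
fusion category over $\mathbb{C}$ is the centre of a fusion category exactly
when its Witt class is trivial~\cite{DMNO}. D\'ecoppet and
Stroi\'nski~\cite{DS} showed that no new finite tensor categories arise as
centres if one asks only that the projective objects have duals. Beyond this
obstruction, Henriques~\cite{He} obtained the modular categories of loop groups
as centres of bicommutant categories, and Kong and Zheng~\cite{KZ} obtained all
modular categories by passing to centres of monoidal categories enriched in a
braided category. By (2), the usual notion of centre suffices, even for finite
categories, once duals are given up. On the homotopical side, the natural
operations on Hochschild cochains are known to form an
$E_2$-operad~\cite{BBM}. Results (3) and (4) concern the algebras rather than
the operations, and we know of no earlier realization theorem of this kind.

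The starting point is the Cayley functor of~\cite{PS}. It is strong monoidal
but rarely full; there it is made full by equipping its values with Tambara
structures. We instead enlarge the category being acted on, until naturality
alone does the work of those structures. In ordinary category theory one
enlargement is enough. Up to homotopy we need a whole diagram of them.

Several ingredients are borrowed. Our computation for triangular matrices is a
categorical form of Happel's~\cite{Ha}. Gluing a diagram over a poset without
changing its cohomology goes back to Gerstenhaber and Schack~\cite{GS}. Testing
natural transformations on finite ordinals is the method of To\"en~\cite{To},
and the invariance of Hochschild cohomology under adding modules is in the work
of Lowen and Van den Bergh~\cite{LV}. Full embeddings into bimodules have a
long history for $C^*$-tensor categories; see~\cite{BHP}.

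\section{Centres and actions}

Until Section~\ref{sec-homotopy}, categories are ordinary ones. We suppress
associativity and unit constraints where we can, write $I$ for the unit, and
often write $XY$ for $X \ox Y$.

An object of $\Z\T$ is an object $Z$ of $\T$ with a \emph{half-braiding}, that
is, a natural isomorphism $u_X:ZX \ra XZ$ satisfying
\begin{equation}\label{eq-half}
    u_{XY} = (X u_Y)\circ(u_X Y).
\end{equation}
It follows that $u_I=1$. Morphisms are the morphisms of $\T$ commuting with the
half-braidings, and the braiding of $\Z\T$ is given by $u$.

For a small promonoidal $\V$-category $\A$, the functor category $[\A,\V]$ has
a convolution tensor product which preserves colimits in each variable. Every
monoidal structure on $[\A,\V]$ with this property arises so~\cite{Day}. We use
only $\V=\Set$ and $\V=\Vect_k$, where $\V$-naturality is the same as
naturality.

An \emph{action} of a monoidal category $\B$ on a category $\N$ is a strong
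monoidal functor
\[
    \Upsilon:\B \ra [\N,\N],
\]
which we call its \emph{Cayley functor}. We write $XM$ for $\Upsilon(X)(M)$.
The action is \emph{full} when $\Upsilon$ is fully faithful. Thus each natural
family $ZM \ra Z'M$ is required to be $\theta M$ for a unique
$\theta:Z \ra Z'$.

\section{A full Cayley functor}

Let $\B$ be a monoidal category with finite coproducts, preserved by the tensor
product in each variable. Call a set $\G$ of objects \emph{admissible} when it
contains $I$, has a coproduct $G$, and satisfies the following conditions for
all objects $X$ and $Z$:
\begin{itemize}
\item for each $H \in \G$, the morphism $XH \ra XG$ is monic;
\item the morphisms $Zg:ZH \ra ZX$, for $H \in \G$ and $g:H \ra X$, are jointly
epic.
\end{itemize}
Given such a set, let $\N$ be the category of triples
\[
    M=(M_0,\; M_1,\; m:M_0 G \ra M_1),
\]
a morphism being a pair of morphisms compatible with $m$. It has finite
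coproducts, formed componentwise. The formula $XM=(XM_0,XM_1,Xm)$ defines an
action of $\B$ which preserves them in each variable.

\begin{proposition}\label{prop-cayley}
The action of $\B$ on $\N$ is full.
\end{proposition}

\begin{proof}
Take a natural family $\phi_M:ZM \ra Z'M$. Let $\phi^0_X:ZX \ra Z'X$ be its
first component at $(X,XG,1)$, and let $\phi^1_X:ZX \ra Z'X$ be its second
component at $(0,X,0G \to X)$. Both are natural in $X$. Naturality of $\phi$
for the evident morphisms
\[
    (M_0,M_0G,1) \ra M \longleftarrow (0,M_1,0G \to M_1)
\]
gives $\phi_M=(\phi^0_{M_0},\phi^1_{M_1})$ for every $M$.

For $M=(X,XG,1)$, the fact that $\phi_M$ is a morphism of $\N$ says that
$\phi^1_{XG}=\phi^0_X G$. Since $Z'XH \ra Z'XG$ is monic, we deduce
\[
    \phi^1_{XH}=\phi^0_X H \qquad \text{for all } H \in \G.
\]
Taking $H=I$ gives $\phi^1=\phi^0$. Taking $X=I$ gives $\phi^1_H=\theta H$,
where $\theta=\phi^0_I$. So $\phi^1_X$ and $\theta X$ agree after composing
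with each $Zg:ZH \ra ZX$, and hence are equal. Therefore $\phi_M=\theta M$.
The equation $\theta=\phi^0_I$ shows that $\theta$ is unique.
\end{proof}

\section{Triangular matrices}

Now suppose that $\B$ has a braiding $c_{X,Y}:XY \ra YX$. Suppose that it acts
on $\N$, that both categories have finite coproducts, and that the tensor
product and the action preserve these in each variable.

A right action of the reversed monoidal category $\B^{\mathrm{rev}}$ is the
same as a left action of $\B$. So $\B$ acts on the left of $\N$ and
$\B^{\mathrm{rev}}$ acts on the right. The two hexagon axioms say that the
isomorphisms
\begin{equation}\label{eq-middle}
    c_{Y,X}M:YXM \ra XYM
\end{equation}
make these actions into a bimodule structure. We may therefore form the
monoidal category of triangular matrices
\[
    \T=\begin{pmatrix}\B & \N\\ 0 & \B^{\mathrm{rev}}\end{pmatrix}.
\]
Its underlying category is $\B\times\N\times\B$, its unit is $(I,0,I)$, and
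\[
    (X,M,Y)\ox(X',M',Y')=(XX',\; XM'+Y'M,\; Y'Y).
\]
Apart from distributivity, the only associativity constraint that we cannot
suppress is~\eqref{eq-middle}.

\begin{proposition}\label{prop-triangle}
If the action is full then the first projection $\Z\T \ra \B$ is a braided
monoidal equivalence.
\end{proposition}

\begin{proof}
Let $u$ be a half-braiding on $(Z,P,Z')$. Its component at $(I,0,0)$ is an
isomorphism $(Z,0,0)\cong(Z,P,0)$, so $P$ is initial.

Each object of $\T$ is a coproduct of three objects $(X,0,0)$, $(0,M,0)$ and
$(0,0,Y)$, and the tensor product preserves finite coproducts. So $u$ amounts
to three natural isomorphisms
\[
    \sigma_X:ZX \ra XZ, \qquad \phi_M:ZM \ra Z'M, \qquad
    \sigma'_Y:YZ' \ra Z'Y,
\]
and it suffices to impose~\eqref{eq-half} on pairs of objects of those three
kinds. Five of the nine kinds of pair have initial product and give no
condition. Two more say that $\sigma$ and $\sigma'$ are half-braidings in $\B$
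and $\B^{\mathrm{rev}}$. The remaining two give
\begin{align*}
    (c_{Z',X}M)\circ\phi_{XM} &= (X\phi_M)\circ(\sigma_X M), \\
    \phi_{YM}\circ(c_{Y,Z}M) &= (\sigma'_Y M)\circ(Y\phi_M).
\end{align*}
As the action is full, $\phi_M=\theta M$ for a unique isomorphism
$\theta:Z \ra Z'$, and we may cancel $M$ from both equations. By naturality of
$c$, they become
\[
    \sigma_X=c_{Z,X} \qquad\text{and}\qquad \sigma'_Y=c_{Y,Z'}.
\]
These formulas do define half-braidings, by the hexagon axioms. So the objects
of $\Z\T$ correspond to the isomorphisms $\theta:Z \ra Z'$ of $\B$.

A morphism from $\theta$ to $\theta_1$ is a pair $(f,f')$ with
$\theta_1\circ f=f'\circ\theta$, since compatibility with $\sigma$ and
$\sigma'$ follows from naturality of $c$. Hence the first projection is an
equivalence. It is strong monoidal, and it preserves the braiding because
$\sigma_X=c_{Z,X}$.
\end{proof}

The next construction lets us dispense with coproducts.

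\begin{proposition}\label{prop-cut}
Let $\T_0$ be a full monoidal subcategory of a small monoidal category $\T$.
There is a small monoidal category $\T'$ whose centre is isomorphic, as a
braided monoidal category, to the full subcategory of $\Z\T$ consisting of the
pairs $(Z,u)$ with $Z \in \T_0$.
\end{proposition}

\begin{proof}
Let $S=\{1,a,b\}$ be the monoid in which $sa=a$ and $sb=b$ for all $s$,
regarded as a discrete monoidal category. Let $\T'$ be the full monoidal
subcategory of $\T\times S$ consisting of the $(X,s)$ for which $s\neq 1$ or
$X\in\T_0$. Only $1$ is central in $S$, so an object with a half-braiding has
the form $(Z,1)$ with $Z\in\T_0$. The half-braiding consists of natural
isomorphisms $u^1$ on $\T_0$ and $u^a,u^b$ on $\T$, subject to
\[
    u^{st}_{XY}=(Xu^t_Y)\circ(u^s_X Y).
\]
The case $s=t=a$ says that $u^a$ is a half-braiding in $\T$, so $u^a_I=1$. The
case $t=a$ and $Y=I$ then gives $u^s_X=u^a_X$ for all $s$. Conversely, a
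half-braiding on $Z$ in $\T$ provides such a triple. The morphisms, tensor
products and braidings visibly correspond.
\end{proof}

\begin{theorem}\label{thm-braided}
Let $\B$ be a braided monoidal category. In each of the following cases there
is a monoidal category $\T$, of the kind stated, with a braided monoidal
equivalence $\Z\T\simeq\B$.
\begin{enumerate}[{\upshape (a)}]
\item If $\B$ is small, so is $\T$.

\item If $\B=[\A,\V]$ for a small braided promonoidal $\V$-category $\A$, where
$\V$ is $\Set$ or $\Vect_k$, then $\T=[\A',\V]$ for a small promonoidal
$\V$-category $\A'$.

\item If $\B$ is a finite $k$-linear abelian category whose tensor product is
bilinear and right exact (respectively, exact) in each variable, then so is
$\T$.
\end{enumerate}
The equivalence is $k$-linear in the linear cases.
\end{theorem}

\begin{proof}
In case (b), the unit and the representables form an admissible set, because
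coproduct injections are monic and the tensor product preserves colimits.
Define $\N$ and $\T$ as above and apply Propositions~\ref{prop-cayley}
and~\ref{prop-triangle}. The functor $-\ox G$ preserves colimits, so it is
given by an endomodule of $\A$, and $\N$ is the category of $\V$-valued
$\V$-functors on the collage of that module. Thus $\T=[\A',\V]$, where $\A'$ is
the disjoint union of the collage and two copies of $\A$. Its tensor product
preserves colimits in each variable, so it is a convolution.

In case (c), the unit and a projective generator form an admissible set. Write
$\B$ as the category of finite-dimensional modules over a finite-dimensional
algebra. Then $-\ox G$ is given by a finite-dimensional bimodule, and $\N$ is
the category of finite-dimensional modules over the associated triangular
matrix algebra. Kernels and cokernels in $\N$ are formed componentwise, so $\T$
inherits the exactness properties of $\B$.

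In case (a), choose an infinite cardinal $\kappa$ at least as large as the set
of objects of $\B$. Let $\B_1$ be a small model for the free completion of $\B$
under coproducts of at most $\kappa$ objects. It is braided monoidal, and the
objects of $\B$ form an admissible set in it. We obtain a small $\T$ with
$\Z\T\simeq\B_1$. Now apply Proposition~\ref{prop-cut}, taking for $\T_0$ the
objects isomorphic to some $(X,0,Y)$ with $X,Y\in\B$.
\end{proof}

For example, the Fibonacci modular category has non-trivial Witt class. By the
construction in (c), it is nevertheless the centre of a finite abelian monoidal
category with exact tensor product and eight simple objects.

\section{The Cayley functor up to homotopy}\label{sec-homotopy}

We now use $\infty$-categories, as in~\cite{HTT,HA}. We write $[\C,\D]$ for the
$\infty$-category of functors, $\Map$ for mapping spaces, and $\map$ for
mapping spectra. Besides the equivalence between functors into $\Cat$ and
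cocartesian fibrations, we need three known facts.
\begin{enumerate}[(i)]
\item The inclusion $\iota:\Delta \ra \Cat$ of the non-empty finite ordinals is
dense: each small $\infty$-category $\C$ is the colimit of the $[n]$ over
$\Delta_{/\C}$. This follows from the comparison with complete Segal
spaces~\cite{JT}.

\item For functors $X,Y:\C \ra \D$, the space $\Map(X,Y)$ is the limit of the
spaces $\Map(Xc,Yc')$ over the twisted arrow $\infty$-category $\Tw(\C)$ of
arrows $c \to c'$; see \cite[Section 5]{GHN}. Moreover, $\Tw(\C)$ has the weak
homotopy type of $\C$.

\item Each small $\infty$-category is a localization of a poset;
see~\cite{BK} and \cite[Section 6.3.7]{Ker}.
\end{enumerate}
We also use repeatedly that, if $\C$ is weakly contractible, a cone over $\C$
whose legs are all equivalences is a limit cone.

Let $\B$ be a small monoidal $\infty$-category. We treat two cases together. In
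the \emph{plain case}, $\M$ is the $\infty$-category of small
$\infty$-categories with a left action of $\B$. In the \emph{stable case}, $\B$
is stable and idempotent complete, its tensor product is exact in each
variable, and $\M$ is the $\infty$-category of left $\B$-modules among small
stable idempotent complete $\infty$-categories and exact functors.

The forgetful functor $U:\M \ra \Cat$ has a left adjoint $F$, with unit $y$
say. On ordinals it is
\[
    F[n]=\B\times[n] \qquad\text{or}\qquad
    F[n]=\B\ox[[n]^\op,\Sp]^{\omega}
\]
in the two cases, where $\omega$ denotes the compact objects. For $i\le j$ in
$[n]$, acting on the arrow $y_i \to y_j$ gives an equivalence
\begin{equation}\label{eq-free}
    \Map_\B(Z,Z')\simeq\Map_{F[n]}(Zy_i,Z'y_j).
\end{equation}
This is clear in the plain case. In the stable case, mapping spectra between
pure tensors are tensor products of mapping spectra, and the mapping spectrum
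from the $i$th representable to the $j$th is the sphere.

Let $\K$ be the full subcategory of $\M$ spanned by the $F[n]$, and from now on
regard $U$ as a functor $\K \ra \Cat$. For functors $X,Y$ from a small
$\infty$-category to $\Cat$, let $\Nat(X,Y)$ be the $\infty$-category defined by
\[
    \Map(\D,\Nat(X,Y))\simeq\Map(\D\times X,Y)\simeq\Map(X,[\D,Y]).
\]
The actions of $\B$ on the objects of $\K$ assemble to an action on $U$.

\begin{proposition}\label{prop-diagram}
The resulting functor $\B \ra \Nat(U,U)$ is fully faithful.
\end{proposition}

\begin{proof}
For $M\in\K$, the adjunction identifies the $\infty$-category of morphisms
$F[n] \ra M$, with $[n]$ varying in $\Delta$, with $\Delta_{/UM}$. By (i), the
unit $y:\iota \ra UF$ therefore exhibits $U$ as the left Kan extension of
$\iota$ along $F:\Delta \ra \K$. Apply this universal property, and then (ii),
to maps into $[\D,U]$ for all $\D$. We obtain
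\[
    \Nat(U,U)\simeq\Nat(\iota,UF)\simeq
    \lim_{(f:[m]\to[n])\,\in\,\Tw(\Delta)}[[m],UF[n]].
\]
The component at $f$ of the functor in question is
\[
    \B \ra [[m],UF[n]], \qquad Z\longmapsto (i\mapsto Zy_{f(i)}).
\]
By (ii), the mapping space between the images of $Z$ and $Z'$ is the limit over
$\Tw([m])$ of the spaces $\Map(Zy_{f(i)},Z'y_{f(j)})$ with $i\le j$. Since
$[m]$ is weakly contractible, \eqref{eq-free} shows that this component is
fully faithful.

Mapping spaces in a limit of $\infty$-categories are limits of mapping spaces,
and $\Tw(\Delta)$ is weakly contractible because $\Delta$ has a terminal
object. So the functor into the limit is fully faithful too.
\end{proof}

Next we replace the diagram $U$ by a single $\infty$-category.

\begin{proposition}\label{prop-total}
There are a small poset $P$, a cocartesian fibration $p:\E \ra P$ with $\E$
small, and an action of $\B$ on $\E$ over $P$, whose Cayley functor
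$\B \ra [\E,\E]$ is fully faithful. In the stable case the fibres are stable,
the transport functors are exact, and the action on each fibre is exact in each
variable.
\end{proposition}

\begin{proof}
By (iii), choose a localization $q:P \ra \K$ with $P$ a poset. Composition with
$q$ is fully faithful on functors into $\Cat$, and it commutes with
$\D\times-$. Hence $\Nat(U,U)\simeq\Nat(Uq,Uq)$.

Let $p:\E \ra P$ be the cocartesian fibration classified by $Uq$. Passing to
fibrations also commutes with the action of $\Cat$ by products. So $\B$ acts on
$\E$ over $P$, and $\Nat(Uq,Uq)$ is identified with the full subcategory of
$[\E,\E]_{/P}$ spanned by the functors preserving cocartesian arrows.

Now $[\E,\E]_{/P}$ is the fibre of $[\E,\E] \ra [\E,P]$ over $p$. Since
$[\E,P]$ is a poset, the inclusion of its object $p$ is fully faithful.
Therefore $[\E,\E]_{/P} \ra [\E,\E]$ is fully faithful, and
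Proposition~\ref{prop-diagram} gives the first assertion. The second holds
because the fibres and transport functors are objects and morphisms of $\M$.
\end{proof}

\section{Hochschild cohomology}

For an associative (that is, $E_1$) ring spectrum $A$, we identify the monoidal
$\infty$-category of $A$-bimodules with that of colimit preserving endofunctors
of $\Mod_A$. The endomorphism spectrum of the unit in a stable monoidal
$\infty$-category is an $E_2$-ring, functorially for exact monoidal functors.
The \emph{Hochschild cohomology} $\HH(A)$ is this $E_2$-ring for
$A$-bimodules. For an algebra $A$ over an $E_\infty$-ring $k$, using
$k$-linear bimodules gives an $E_2$-algebra $\HH_k(A)$ over $k$. See
\cite[Sections 4.8, 5.3 and 7.1]{HA}.

\begin{proposition}\label{prop-bimodules}
Let $\B$ be a small stable idempotent complete monoidal $\infty$-category whose
tensor product is exact in each variable. There are an associative ring
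spectrum $A$ and a fully faithful exact monoidal functor from $\B$ to
$A$-bimodules.
\end{proposition}

\begin{proof}
Take $p:\E \ra P$ from the stable case of Proposition~\ref{prop-total}. Let
$\N$ be the full subcategory of $[\E^\op,\Sp]$ spanned by the functors which
are exact on each fibre. It is closed under limits and colimits, so it is
stable, presentable and reflective. Let $j:\E \ra \N$ be the composite of the
Yoneda functor, $\Sigma^\infty_+$ and the reflection. Then
\begin{equation}\label{eq-yoneda}
    \Map_\N(je,X)\simeq\Omega^\infty X(e).
\end{equation}
It follows that $j$ is exact on each fibre and that the $je$ are compact
generators of $\N$. Since $\N$ is a localization of the free stable
cocompletion of $\E$, composition with $j$ is fully faithful on colimit
preserving endofunctors of $\N$.

We claim that $j$ induces equivalences
\begin{equation}\label{eq-comparable}
    \Map_\E(e',e)\simeq\Map_\N(je',je) \qquad\text{whenever } p(e')\le p(e).
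\end{equation}
Put $i=p(e)$, and let $X$ be the left Kan extension of $\map_{\E_i}(-,e)$ along
$\E_i^\op \ra \E^\op$. The $\infty$-category of arrows from a given $e'$ to
objects of $\E_i$ is empty unless $p(e')\le i$. When $p(e')\le i$, it has as
initial object the cocartesian arrow $e' \to t(e')$, where $t$ is the transport
to $\E_i$. So $X(e')$ is $0$ in the first case and $\map_{\E_i}(t(e'),e)$ in
the second. As transport is exact, $X$ lies in $\N$. By the stable Yoneda lemma
for $\E_i$, it corepresents the right-hand side of~\eqref{eq-yoneda}. Thus
$X\simeq je$. The canonical map
$\Map_\E(e',e) \ra \Omega^\infty X(e')$ is the equivalence given by the
cocartesian arrow, which proves~\eqref{eq-comparable}.

The action of $\B$ on $\E$ extends by colimits to $[\E^\op,\Sp]$. The right
adjoint of the action of $Z$ is restriction along $Z-:\E \ra \E$, and this
preserves $\N$. So the action is compatible with the reflection and descends to
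$\N$; see \cite[Section 2.2.1]{HA}. We obtain an action on $\N$ by colimit
preserving functors, for which $j$ is equivariant. It is exact in $Z$, since
$Z\mapsto j(Ze)$ is exact for each generator $je$.

For $Z,Z'\in\B$ we now have
\begin{align*}
\Map_{[\N,\N]}(Z-,Z'-)
    &\simeq \lim_{(e'\to e)\,\in\,\Tw(\E)}\Map_\N(j(Ze'),j(Z'e)) \\
    &\simeq \lim_{(e'\to e)\,\in\,\Tw(\E)}\Map_\E(Ze',Z'e) \\
    &\simeq \Map_\B(Z,Z').
\end{align*}
The second step uses~\eqref{eq-comparable}, which applies because
$p(Ze')=p(e')\le p(e)=p(Z'e)$. The third is Proposition~\ref{prop-total}. All
the steps are compatible with the maps out of $\Map_\B(Z,Z')$ given by the
actions. So $\B \ra [\N,\N]$ is fully faithful.

It remains to arrange for a single generator. Choose an infinite cardinal
$\kappa$ at least as large as the set of equivalence classes of objects of
$\E$. Let $Q\in\N$ be the sum of $\kappa$ copies of $je$ for each such class,
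and let $\D$ be the thick subcategory generated by $Q$. Each $ZQ$ is a retract
of $Q$, so the action restricts to $\D$. Each $je$ is a retract of $Q$, so $\D$
contains the subcategory $\N^\omega$ of compact objects.

The functor $Z-:\N \ra \N$ preserves filtered colimits. Hence it, and its
restriction to $\D$, are both left Kan extensions of its restriction to
$\N^\omega$. Restriction of natural transformations therefore gives
\[
    \Map_{[\N,\N]}(Z-,Z'-)\simeq\Map_{[\D,\N]}(Z-,Z'-)
    \simeq\Map_{[\N^\omega,\N]}(Z-,Z'-),
\]
and $\B \ra [\D,\D]$ is fully faithful. Finally, $\D$ is generated as a thick
subcategory by one object, so its Ind-completion is $\Mod_A$ for a ring
spectrum $A$; see \cite[Section 7.1.2]{HA}. Ind-extension is a fully faithful
exact monoidal functor from exact endofunctors of $\D$ to $A$-bimodules.
\end{proof}

\begin{theorem}\label{thm-deligne}
\leavevmode
\begin{enumerate}[{\upshape (a)}]
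\item Every $E_2$-monoid in spaces is equivalent to the $E_2$-monoid of
endomorphisms of the identity functor of a small $\infty$-category.

\item Every $E_2$-ring spectrum $R$ is equivalent, as an $E_2$-ring, to
$\HH(A)$ for some associative ring spectrum $A$.

\item Let $k$ be an $E_\infty$-ring for which $k\ox_{k\ox k}k \ra k$ is an
equivalence. Every $E_2$-algebra $R$ over $k$ is equivalent, as such, to
$\HH_k(A)$ for some associative $k$-algebra $A$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), regard the given $E_2$-monoid as the endomorphisms of the unit in a
monoidal $\infty$-category $\B$ with one object. The Cayley functor from the
plain case of Proposition~\ref{prop-total} is monoidal, so it induces a map of
$E_2$-monoids on endomorphisms of the units. This map is an equivalence by full
faithfulness.

For (b), take $\B$ to be the monoidal $\infty$-category of perfect
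$R$-modules. The $E_2$-ring of endomorphisms of its unit is $R$; see
\cite[Section 7.1.2]{HA}. The functor of Proposition~\ref{prop-bimodules}
induces a map of $E_2$-rings $R \ra \HH(A)$. It is an equivalence, since a fully
faithful exact functor preserves mapping spectra.

For (c), take the same $A$. The action of $\B$ makes $\Mod_A$ a module over the
$k$-linear monoidal $\infty$-category $\Mod_R$. Thus $\Mod_A$ is $k$-linear,
$A$ is a $k$-algebra, and the equivalence of (b) factors as
\[
    R \ra \HH_k(A) \ra \HH(A),
\]
the first arrow being a map of $E_2$-algebras over $k$. The hypothesis says
that $k$ is an idempotent algebra over $k\ox k$. Since
\[
    A\ox_k A^\op\simeq(A\ox A^\op)\ox_{k\ox k}k,
\]
restriction from $k$-linear bimodules to all bimodules is fully faithful. So
the second arrow is an equivalence, and hence so is the first.
\end{proof}

\section{Ground fields}

Over a field $k$, associative algebras are modelled by dg algebras, and
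$\HH_k(A)$ is computed by the usual cochain complex. The construction above
uses functors into $\Cat$, which do not see the $k$-linear structure. We shall
show that no other construction can do better.

Recall some facts about cochains~\cite{Ge,GJ,GV}. For a graded module $A$ over
a commutative ring, let
\[
    C(A)=\prod_{n\ge0}\mathrm{Hom}(A^{\ox n},A),
\]
graded by total degree. It has brace operations $f\{g_1,\dots,g_r\}$, given by
signed sums of substitutions, and a bracket $[f,g]=f\{g\}\mp g\{f\}$. An
element $m$ of degree $2$ always satisfies $[m,m\{m\}]=0$. If $m\{m\}=0$, then
$\delta=[m,-]$ is a differential, and $f\cdot g=\pm m\{f,g\}$ makes the
cohomology an associative, graded commutative algebra. For cocycles $\xi,f,g$
of degrees $1,0,0$ we have
\begin{equation}\label{eq-leibniz}
    [\xi,f\cdot g]-[\xi,f]\cdot g-f\cdot[\xi,g]=\pm\,\delta(\xi\{f,g\}).
\end{equation}
These statements follow formally from the brace relations, so they hold
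whatever arities occur in $m$. For a dg algebra, $m$ is made from the
differential and the multiplication, and the cohomology is the graded algebra
$\HH^*_k(A)$.

The next proposition uses the Kodaira--Spencer class of a dg algebra and its
obstruction to lifting modulo $p^2$.

\begin{proposition}\label{prop-obstruction}
Let $A$ be a dg algebra over a field $k$ such that $\HH^*_k(A)$ is an algebra
$R$ concentrated in degree $0$.
\begin{enumerate}[{\upshape (a)}]
\item If $k$ has characteristic $0$, every derivation $\partial$ of $k$ extends
to a derivation of $R$.

\item If $k$ has characteristic $p$, there is a commutative ring $\tilde R$,
not required to have a unit, in which $p\tilde R$ is the annihilator of $p$ and
$\tilde R/p\tilde R\cong R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a homogeneous basis of $A$ and write $C=C(A)$ for the $k$-linear cochains.

(a) Regard $C$ as contained in the complex of $\Q$-multilinear cochains. Let
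$\nabla:A \ra A$ apply $\partial$ to the coordinates in the chosen basis; it is
a $\Q$-linear cochain of degree $1$. The Leibniz rule shows that $[\nabla,-]$
preserves $C$, and that
\[
    [\nabla,\lambda f]=\partial(\lambda)f+\lambda[\nabla,f]
    \qquad\text{for }\lambda\in k,\ f\in C.
\]
In particular $\delta\nabla$ is a cocycle of degree $2$ in $C$. So
$\delta\nabla=\delta h$ for some $h\in C$, and $\xi=\nabla-h$ is a cocycle. The
operator $[\xi,-]$ preserves $C$ and commutes with $\delta$, so it induces an
additive map $D:R \ra R$ with $D(\lambda r)=\partial(\lambda)r+\lambda D(r)$.
Since $\nabla$ is unary, $\xi\{f,g\}=-h\{f,g\}$ lies in $C$ for $f,g\in C$. By
\eqref{eq-leibniz}, $D$ is a derivation. It extends $\partial$.

(b) Let $\tilde k$ be a Cohen ring of $k$ reduced modulo $p^2$, and let
$\tilde A$ be the free graded $\tilde k$-module on the chosen basis. With
$\tilde C=C(\tilde A)$, there is an exact sequence
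\begin{equation}\label{eq-lift}
    0 \ra C \stackrel{p}{\ra} \tilde C \ra C \ra 0.
\end{equation}
Lift $m$ to $\tilde m\in\tilde C$. Then $\tilde m\{\tilde m\}=p\,o$ for a
unique $o\in C$ of degree $3$, and $[\tilde m,\tilde m\{\tilde m\}]=0$ gives
$\delta o=0$. Write $o=\delta h$ and replace $\tilde m$ by $\tilde m-ph$. Now
$\tilde m\{\tilde m\}=0$, so~\eqref{eq-lift} is a sequence of complexes, and
$\tilde R=H^0(\tilde C)$ is a commutative ring. As $H^{\pm1}(C)=0$, we get an
exact sequence
\[
    0 \ra R \ra \tilde R \ra R \ra 0
\]
in which the surjection is multiplicative and the composite
$\tilde R \ra R \ra \tilde R$ is multiplication by $p$. This is the assertion.
\end{proof}

Two familiar algebras violate these conditions. One comes from four lines
through a point. The other is Koblitz's example from~\cite{BO}, whose failure to
lift modulo $p^2$ is treated in~\cite{Zd}. We include both verifications.

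\begin{theorem}\label{thm-fields}
For a field $k$, the following are equivalent:
\begin{enumerate}[{\upshape (a)}]
\item every $E_2$-algebra over $k$ is equivalent to $\HH_k(A)$ for some dg
$k$-algebra $A$;

\item every finite-dimensional commutative $k$-algebra, placed in degree $0$,
is isomorphic to the graded algebra $\HH^*_k(A)$ for some dg $k$-algebra $A$;

\item $k$ is an algebraic extension of $\Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
For a number field $K$ we have $K\ox K\simeq K\ox_\Q K$, and the multiplication
is the projection onto a direct factor. So $K\ox_{K\ox K}K\simeq K$. Passing to
filtered colimits and applying Theorem~\ref{thm-deligne}(c), we see that (c)
implies (a). Clearly (a) implies (b). We suppose that (c) fails and show that
(b) does too.

Suppose first that $k$ has characteristic $0$. It contains a transcendental
element $t$ and has a derivation $\partial$ with $\partial t=1$. Put
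\[
    f=xy(x+y)(x+ty) \qquad\text{and}\qquad R=k[x,y]/\big((f)+(x,y)^5\big).
\]
Assume that a derivation $D$ of $R$ extends $\partial$. In characteristic $0$,
derivations preserve the nilradical, which here is $(x,y)$. Let $D_0$ be the
derivation of $k[x,y]$ which extends $\partial$ and sends $x$ and $y$ to the
linear parts of $Dx$ and $Dy$. Then $D_0f$ is a form of degree $4$ vanishing in
$R$, so it is a scalar multiple of $f$. The four linear factors of $f$ are
pairwise coprime, so $D_0$ sends each to a scalar multiple of itself. The first
three factors give $D_0x=ax$ and $D_0y=ay$ for a single $a\in k$. But then
\[
    D_0(x+ty)=a(x+ty)+y,
\]
which is not a multiple of $x+ty$. By Proposition~\ref{prop-obstruction}(a),
the algebra $R$ contradicts (b).

Now suppose that $k$ has characteristic $p$. Put
\[
    R=k[x_1,\dots,x_6]/(x_1^p,\dots,x_6^p,\;u+v+w),
\]
where $u=x_1x_2$, $v=x_3x_4$ and $w=x_5x_6$. Assume that there is a ring
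$\tilde R$ as in Proposition~\ref{prop-obstruction}(b), and lift the $x_i$ to
it. The elements $x_i^p$ and $u+v+w$ lie in $p\tilde R$, whose square is zero.
Hence $u^p$, $v^p$, $w^p$ and $(u+v+w)^p$ all vanish in $\tilde R$. So the
integral polynomial
\[
    S(u,v,w)=\big((u+v+w)^p-u^p-v^p-w^p\big)/p
\]
gives an element of $\tilde R$ annihilated by $p$. This element lies in
$p\tilde R$, so $S(u,v,w)=0$ in $R$.

To see that this is false, grade $R$ by $\mathbb{Z}^3$, giving $x_{2i-1}$ and
$x_{2i}$ the degrees $e_i$ and $-e_i$. The part of degree $0$ is
\[
    k[u,v,w]/(u^p,v^p,w^p,u+v+w)\cong k[u,v]/(u^p,v^p).
\]
The coefficient of $u^{p-1}v$ in $S(u,v,-u-v)$ is $\pm1$, so $S(u,v,w)\neq0$ in
$R$. Thus $R$ again contradicts (b).
\end{proof}

\begin{remark}
In characteristic $0$ the operad $E_2$ is formal~\cite{Ta,Fr}, so each
Gerstenhaber algebra is the cohomology of an $E_2$-algebra. Over $\Q$, or any
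algebraic extension of it, each Gerstenhaber algebra is therefore the
Hochschild cohomology of a dg algebra, with the bracket coming from its
$E_2$-structure. Over $\mathbb{C}$, Theorem~\ref{thm-fields} shows that this
fails even for finite-dimensional commutative algebras with zero bracket. By
contrast, Theorem~\ref{thm-braided} places no restriction on the field.
\end{remark}

\end{document}
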